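\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hh}{\widehat{h}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\title[Heights of subvarieties in one-parameter families]{Heights of subvarieties in one-parameter families of endomorphisms defined over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gauthier and Vigny \cite{GV2} extended the specialization theorem of Call and Silverman \cite{CS} to subvarieties: in a family of polarized endomorphisms over a curve, the canonical height of $Y_t$ is a multiple of the height $h(t)$ of the parameter, up to $o(h(t))$. We show that it is a Weil height on the curve, up to $o(\log h(t))$. Tate's error term $O(h(t)^{1/2})$ follows for every subvariety, and in particular for the critical height on $\PP^N$.

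When the orbit of the subvariety avoids the indeterminacy loci of the degenerate maps, we show that the error is bounded.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a smooth projective curve over a number field $\K$, and let $f:X\to X$ be an endomorphism of a projective variety over $\K(B)$. Assume that $f$ is polarized, i.e.\ $f^*L\simeq L^{\otimes d}$ with $L$ ample and $d\geq2$. Fix a Weil height $h_B\geq 2$ of degree one on $B$. For a point $P\in X(\K(B))$, Call and Silverman \cite[Theorem~4.1]{CS} proved that
\begin{equation}\label{CS}
\hh_{f_t}(P_t)=\hh_f(P)\,h_B(t)+o(h_B(t)),\qquad t\in B(\Qb),
\end{equation}
where $\hh_f$ is the canonical height of the generic fiber. For elliptic surfaces, Tate \cite{Tate} had shown much more: the left-hand side is a Weil height on $B$, so that the error is $O(h_B^{1/2})$. Call and Silverman asked to what extent this persists in dynamics. Tate's theorem was extended to polynomials by Ingram \cite{I1} and to totally Fatou points of $\PP^1$ by DeMarco and Mavraki \cite{DM}. For points in an arbitrary polarized family, Ingram \cite{I2} obtained the error $O(h_B^{2/3})$, and $O(h_B^{1/2})$ when $B$ is rational.

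In this article, we replace $P$ by a subvariety $Y$ of positive dimension, and we use Zhang's canonical height \cite{Zhang}. The main example is the critical divisor of an endomorphism of $\PP^N$, whose height is the \emph{critical height}. Another one is the diagonal of $\PP^1\times\PP^1$, which gives the Arakelov--Zhang pairing of two rational maps of the same degree. The analogue of \eqref{CS} is due to Ingram \cite{I3} for the critical divisor and to Gauthier and Vigny \cite{GV2} in general. As far as we know, no error term smaller than a power of $h_B$ was available in this generality. Our main result is the following.

\begin{Theorem}\label{thmA}
Let $Y\subset X$ be a subvariety of dimension $q\geq1$ defined over $\K(B)$. There is an $\mathbb{R}$-divisor $D$ of degree $\hh_f(Y)$ on $B$ with the following property. Let $h_D$ be a Weil height for $D$. There are constants $C$ and $C_\varepsilon$ such that, for all $\varepsilon>0$ and all $t\in B(\Qb)$ outside a fixed finite set,
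\[-\varepsilon\log h_B(t)-C_\varepsilon\leq \hh_{f_t}(Y_t)-h_D(t)\leq C.\]
In particular,
\[\hh_{f_t}(Y_t)=\hh_f(Y)\,h_B(t)+\begin{cases}O(h_B(t)^{1/2})&\text{for every curve }B,\\ o(\log h_B(t))&\text{if }B=\PP^1.\end{cases}\]
\end{Theorem}

The exponent $1/2$ cannot be lowered for general $B$ and $h_B$. Indeed, if $b$ is a non-torsion point of an elliptic curve $B$, the heights attached to $[0]$ and $[b]$ differ by a quantity of order $h_B^{1/2}$ along the multiples of $b$.

The starting point of the proof comes from the dynamics of birational maps. Jonsson and Reschke \cite{JR}, and then Gauthier and Vigny \cite{GV1} in higher dimension, showed that maps defined over a number field satisfy a finite energy condition. In \cite{GV1}, the energy is the contribution of one place to the heights of the iterates of a subvariety. These heights are non-negative and all the contributions are bounded from above, so that none of them can tend to $-\infty$. We apply this argument to the limits of the cycles $f^n_*Y$ at a parameter where $f_t$ degenerates. The link between energy and degenerations was noticed for points of $\PP^1$ by DeMarco and Okuyama \cite{DO}, who also showed that the energy can be infinite for transcendental families. It is used in \cite{DM}.

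What we get in this way is information at the degenerate parameter itself. The main work is to propagate it to nearby parameters, uniformly in the place. We do so by showing that the local height of $f_t^n(Y_t)$ is almost harmonic on disks of radius $|t|^{Cn}$, although the degree of this cycle is exponential in $n$.

\medskip

We now turn to bounded errors. Take $X=\PP^N$ and $\gamma\in B(\Qb)$. Choose a homogeneous lift of $f$ whose coefficients are regular and not all zero at $\gamma$, and let $F_\gamma$ be its value there. Let $I_\gamma\subset\PP^N$ be the zero set of $F_\gamma$, let $f_\gamma$ be the induced map on $\PP^N\setminus I_\gamma$, and let $Y_\gamma$ be the limit of $Y_t$ as $t\to\gamma$. Following the terminology of \cite{GV1}, we say that $Y$ is \emph{good at $\gamma$} if
\begin{equation}\label{good}
f_\gamma^n(Y_\gamma)\cap I_\gamma=\varnothing\qquad\text{for all }n\geq0.\tag{$\star$}
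\end{equation}
This is automatic at all but finitely many $\gamma$.

\begin{Theorem}\label{thmB}
Assume that $X=\PP^N$ and that, for some $m\geq0$, the subvariety $f^m(Y)$ is good at every $\gamma\in B(\Qb)$. Then
\[\hh_{f_t}(Y_t)=h_D(t)+O(1).\]
\end{Theorem}

For points of $\PP^1$, the corresponding statement is contained in \cite{DM}. In \S\ref{examples} we give examples in every dimension, for general pencils of endomorphisms. We have not been able to remove \eqref{good}: for an arbitrary $Y$ of positive dimension, Theorem~\ref{thmA} falls short of a bounded error by a term $o(\log h_B)$, and we do not know whether this term is needed.

\section{Preliminaries}

\subsection{Chow forms and resultants}
Let $Z$ be an effective cycle of pure dimension $q$ and degree $\Delta$ in $\PP^N$, over an algebraically closed field of characteristic zero. A Chow form $R(\ell_0,\dots,\ell_q)$ of $Z$ is a polynomial in $q+1$ linear forms, homogeneous of degree $\Delta$ in each of them. For forms $P_0,\dots,P_q$ of degrees $\nu_0,\dots,\nu_q\geq1$, we denote by $\Res_R(P_0,\dots,P_q)$ their resultant on $Z$. It is a polynomial in their coefficients. We normalize it to be multiplicative in each argument and equal to $R$ on linear forms.

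A \emph{system of degree $\nu$ on $Z$} is a finite tuple $\bP$ of forms of degree $\nu$ without common zero on $Z$. We write $\bx=(x_0,\dots,x_N)$ for the system of coordinates. We use the following classical facts, see \cite[Chapters~3 and~5]{NP} and \cite[\S1]{DKS}.

\begin{itemize}
\item[(R1)] The resultant vanishes if and only if the $P_i$ have a common zero on $Z$.
\item[(R2)] If the forms $P_j$, $j\neq i$, cut $Z$ in a zero-cycle, its $\Delta\prod_{j\neq i}\nu_j$ points have lifts $y_l$ such that $\Res_R(P_0,\dots,P_q)=\prod_lP_i(y_l)$ for every form $P_i$, of any degree.
\item[(R3)] If $\bP$ is a system of degree $\nu$, then
\[\bP_*R(\ell_0,\dots,\ell_q):=\Res_R(\ell_0\circ\bP,\dots,\ell_q\circ\bP)\]
is a Chow form of the direct image of $Z$ by $\bP$, which has degree $\Delta\nu^q$. If $\bP$ has exactly $q+1$ entries, then $\bP_*R=\det(\ell_0,\dots,\ell_q)^{\Delta\nu^q}\Res_R(\bP)$.
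\item[(R4)] Suppose that the coefficients of $R$ are regular functions without common zero on a smooth curve. Then each $R_t$ is a Chow form, and the coefficients of $\Res_R$ are regular and specialize to those of $\Res_{R_t}$.
\end{itemize}
Property (R4) expresses that specialization of cycles commutes with intersection. The normalization is preserved because it can be read on products of linear forms.

\subsection{Local heights of cycles}
We now work over $\C$ or over a complete algebraically closed non-archimedean field. The norm of a vector, or of the coefficient vector of a polynomial, is the Euclidean norm in the first case and the maximum norm in the second. On $\PP^N$ we use the distance $\dist(x,y)=\|x\wedge y\|/(\|x\|\|y\|)$.

For a non-zero polynomial $Q$, we put $\M(Q)=\log\|Q\|$ in the non-archimedean case. Over $\C$, we let $\M(Q)$ be the expectation of $\log|Q|$ when the variables are independent standard complex Gaussians, rescaled so that $\M(x_0)=0$. In both cases, $\M$ is additive on products and $\M(\ell\mapsto\ell(y))=\log\|y\|$. When the number of variables is fixed,
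\begin{equation}\label{mahler}
\M(Q)=\log\|Q\|+O(\deg Q).
\end{equation}
For a system $\bP$ of degree $\nu$ on $Z$, we define
\[\psi_\bP:=\frac1\nu\log\|\bP\|\qquad\text{and}\qquad m_R(\bP):=\frac{\M(\bP_*R)}{(q+1)\Delta\nu^{q+1}}.\]
Differences of such quantities are, up to normalization, the mutual energies of \cite{GV1}. The next lemma is the counterpart of standard properties of the Monge--Amp\`ere energy, see e.g.\ \cite{GZ}.

\begin{lemma}\label{compare}
Let $\bP$ and $\bQ$ be systems on $Z$, and let $a\in\mathbb{R}$.
\begin{enumerate}
\item If $\psi_\bP\leq\psi_\bQ+a$ on $Z$, then $m_R(\bP)\leq m_R(\bQ)+a$.
\item If $\psi_\bQ\leq\psi_\bx$ and $\psi_\bP\leq\alpha\psi_\bQ+(1-\alpha)\psi_\bx+a$ on $Z$, with $0\leq\alpha\leq1$, then
\[m_R(\bP)\leq\alpha^{q+1}m_R(\bQ)+(1-\alpha^{q+1})m_R(\bx)+a.\]
\end{enumerate}
\end{lemma}

\begin{proof}
For systems $\bP_i$ of degrees $\nu_i$, consider the mixed quantity
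\[\frac{\M\big(\Res_R(\ell_0\circ\bP_0,\dots,\ell_q\circ\bP_q)\big)}{(q+1)\Delta\,\nu_0\cdots\nu_q}.\]
Fix $i$ and general forms $\ell_j$, $j\neq i$. By (R2), applying $\M$ in the variable $\ell_i$ gives $\nu_i\sum_l\psi_{\bP_i}(y_l)$, where the $y_l$ do not depend on $\bP_i$. Over $\C$, we then integrate in the other variables. In the non-archimedean case, we choose the other variables integral with general reduction, so that the finitely many norms involved are unchanged by this specialization.

Hence each assumed inequality, used in the $i$-th argument, gives the same inequality for the mixed quantities, with $a/(q+1)$ in place of $a$. Doing this for $i=0,\dots,q$ proves (1). In (2) we obtain a convex combination of mixed quantities in $\bQ$ and $\bx$. The one involving only $\bQ$ has weight $\alpha^{q+1}$, and all the others are at most $m_R(\bx)$.
\end{proof}

\subsection{Nearby cycles}
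From now on, $\kappa:=1/((q+1)\Delta)$. We first need a crude form of an estimate from elimination theory, see \cite[Chapter~3]{NP}.

\begin{lemma}\label{hausdorff}
Let $R$ and $R'$ be Chow forms of cycles $Z$ and $Z'$ of dimension $q$ and degree $\Delta$. Every $x\in Z'$ satisfies
\[\dist(x,Z)\leq C\left(\|R-R'\|/\|R\|\right)^\kappa,\]
where $C$ depends only on $N$, $q$ and $\Delta$, and $C=1$ in the non-archimedean case.
\end{lemma}

\begin{proof}
Assume that $\delta:=\dist(x,Z)>0$. Choose $\ell=(\ell_0,\dots,\ell_q)$ maximizing $|R|$ on the product of the unit balls. By (R2), we have $R(\cdot,\ell_1,\dots,\ell_q)=\prod_{l=1}^\Delta(\cdot)(y_l)$ with $y_l$ above $Z$. In particular $|R(\ell)|\leq\prod_l\|y_l\|$.

On the space of linear forms vanishing at $x$, evaluation at $y_l$ has norm $\dist(x,y_l)\|y_l\|\geq\delta\|y_l\|$. The supremum norm of a product of $\Delta$ linear functions is at least $c$ times the product of their norms, where $c=c(N,\Delta)>0$, and $c=1$ in the non-archimedean case. We may thus replace $\ell_0$ by a form of norm at most $1$ vanishing at $x$, so that $|R|$ is at least $c\delta^\Delta$ times its previous value.

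Repeating this in each argument, we find $\ell'$ such that $|R(\ell')|\geq(c\delta^\Delta)^{q+1}|R(\ell)|$. Since $R'(\ell')=0$ by (R1), the lemma follows.
\end{proof}

The following lemma is our main local tool. Its point is that the required accuracy $\eta$ is only polynomial in $\nu$.

\begin{lemma}\label{flat}
For $t$ in a closed disk of center $t_0$, let $R_t$ be a Chow form of a cycle $Z_t$ of dimension $q$ and degree $\Delta$, and let $\bP_t$ be a system of degree $\nu$ on $Z_t$. Assume that $(\bP_t)_*R_t$ is analytic in $t$. Put $\eta:=1/(12(q+1)\Delta\nu^q)$ over $\C$, and $\eta:=1$ in the non-archimedean case. Assume that every point of every $\bP_t(Z_t)$ is at distance less than $\eta$ from $\bP_{t_0}(Z_{t_0})$.

Then $t\mapsto m_{R_t}(\bP_t)$ is constant in the non-archimedean case. Over $\C$, it differs from a harmonic function by at most $\nu^{-1}\log(1/\eta)$.
\end{lemma}

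\begin{proof}
The Chow form $R^*:=(\bP_{t_0})_*R_{t_0}$ has degree $\delta:=\Delta\nu^q$ in each argument. Choose $\ell$ maximizing $|R^*|$ on the product of the unit balls. Let $w$ be a unit vector above $\bP_{t_0}(Z_{t_0})$. There are forms $\ell_i'$ in the unit ball with $\ell_i'(w)=0$ and $\|\ell_i-\ell_i'\|\leq|\ell_i(w)|$. By (R1), $R^*(\ell')=0$.

In the non-archimedean case, this forces $\max_i|\ell_i(w)|=1$. Over $\C$, Cauchy's estimate on the ball of radius $1+1/\delta$ shows that $R^*$ is $3\delta|R^*(\ell)|$-Lipschitz in each argument on the product of the unit balls. Hence $\max_i|\ell_i(w)|\geq1/(3(q+1)\delta)=4\eta$.

By assumption, a unit vector $w'$ above $\bP_t(Z_t)$ satisfies $\|w'-w\|<1$ (resp.\ $\|w'-w\|\leq 2\eta$ over $\C$) for such a $w$. In both cases we get
\[\eta\leq\|(\ell_0(w'),\dots,\ell_q(w'))\|\leq1/\eta.\]
Therefore $\bQ_t:=(\ell_0\circ\bP_t,\dots,\ell_q\circ\bP_t)$ is a system on $Z_t$. By Lemma~\ref{compare}, $m_{R_t}(\bQ_t)$ and $m_{R_t}(\bP_t)$ differ by at most $\nu^{-1}\log(1/\eta)$. Since $\bQ_t$ has $q+1$ entries, (R3) gives
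\[m_{R_t}(\bQ_t)=\frac{\log|\Res_{R_t}(\bQ_t)|}{(q+1)\Delta\nu^{q+1}}+\text{constant}.\]
The function $\Res_{R_t}(\bQ_t)=((\bP_t)_*R_t)(\ell)$ is analytic and has no zero, by (R1). So the right-hand side is harmonic over $\C$, and constant in the non-archimedean case.
\end{proof}

\subsection{Families over a number field}\label{families}
By a theorem of Fakhruddin \cite[Corollary~2.2]{Fa}, a power of $L$ embeds $X$ in some $\PP^N$ in such a way that $f$ extends to an endomorphism of $\PP^N$. This multiplies all canonical heights by the same constant, so we assume that $X=\PP^N$.

Let $h(Z)$ denote the Weil height of the coefficient vector of a Chow form of $Z$, over $\Qb$ or over $\Qb(B)$. Zhang's canonical height \cite{Zhang} is given by
\begin{equation}\label{defheight}
\hh_f(Z)=\lim_{n\to\infty}\frac{h(f^n_*Z)}{(q+1)\Delta d^{n(q+1)}}.
\end{equation}

Let $F$ be a lift of $f$, let $R$ be a Chow form of $Y$, and put $R_n:=(F^n)_*R$. We enlarge $\K$ and choose a non-empty finite set $\Gamma\subset B(\K)$ such that, on $U:=B\setminus\Gamma$, the coefficients of $F$ and $R$ are regular, each $F_t$ vanishes only at the origin, and $R_t\neq0$. By (R4), $R_n$ is regular on $U$ and specializes to a Chow form of $(f_t^n)_*Y_t$.

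For a place $v$ of $\K$, put $n_v:=[\K_v:\mathbb{Q}_v]/[\K:\mathbb{Q}]$. Given $t\in U(\Qb)$ and functions $\phi_v$ on $U(\C_v)$, we write
\[\Sigma_t(\phi):=\frac1{[\K(t):\K]}\sum_vn_v\sum_{t'}\phi_v(t'),\]
where $t'$ runs through the conjugates of $t$ in $U(\C_v)$.

Choose a uniformizer $z_\gamma\in\K(B)$ at each $\gamma\in\Gamma$. There is a finite set $S$ of places, containing the archimedean ones, such that for $v\notin S$ the residue disks of the points of $\Gamma$ are disjoint and $z_\gamma$ maps the one containing $\gamma$ isomorphically onto the open unit disk. For $v\in S$, we use $z_\gamma/\beta_v$ instead, with $\beta_v\in\K_v^*$ small enough, and we put $\beta_v=1$ for $v\notin S$. At each place, we thus have disjoint disks $W_{\gamma,v}\subset B(\C_v)$, identified with $\{|z|<1\}$ by $z=z_\gamma/\beta_v$.

Let $\lambda_{\gamma,v}$ be equal to $-\log|z|$ on $W_{\gamma,v}$ and to $0$ elsewhere, and let $\lambda_v:=\sum_\gamma\lambda_{\gamma,v}$. These are Weil functions \cite[Chapter~10]{Lang}. In particular, $t\mapsto\Sigma_t(\lambda_\gamma)$ is a Weil height for $[\gamma]$. Moreover, the logarithm of the modulus of a regular function on $U$ is bounded above by $c\lambda_v+c_v$, with $c_v=0$ for almost all $v$.

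We apply this to the coefficients of $F$ and $R$. We also apply it to the coefficients of identities $x_i^m=\sum_jA_{ij}F_j$ and $1=\sum_\alpha a_\alpha R_\alpha$ given by the Nullstellensatz over $\mathcal{O}(U)$, where the $R_\alpha$ are the coefficients of $R$. After enlarging $S$, we get constants $c$ and $c_v\geq0$, with $c_v=0$ for $v\notin S$, such that on $U(\C_v)$
\begin{equation}\label{basic}
\Big|\log\frac{\|F_t(x)\|}{\|x\|^d}\Big|,\quad\big|\log\|R_t\|\big|,\quad|\M(R_t)|\quad\leq\quad c\lambda_v(t)+c_v.
\end{equation}

Put $u_{n,v}(t):=m_{R_t}(F_t^n)$. By \eqref{basic} and Lemma~\ref{compare}, we have $|u_{n+1,v}-u_{n,v}|\leq d^{-n-1}(c\lambda_v+c_v)$. So $u_{n,v}$ converges to a function $G_v$, and
\begin{equation}\label{rate}
|u_{n,v}|\leq2(c\lambda_v+c_v),\qquad|G_v-u_{n,v}|\leq d^{-n}(c\lambda_v+c_v).
\end{equation}
By \eqref{mahler} and \eqref{defheight}, we have $\hh_{f_t}(Y_t)=\Sigma_t(G)$.

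Let $\ord_\gamma R_n$ be the least order at $\gamma$ of a coefficient of $R_n$, and put
\[\omega_{n,\gamma}:=\frac{\ord_\gamma R_n}{(q+1)\Delta d^{n(q+1)}}.\]
As $t\to\gamma$, we have $u_{n,v}=-\omega_{n,\gamma}\lambda_{\gamma,v}+O(1)$. It follows that $\omega_{n,\gamma}$ converges to a real number $\omega_\gamma$, with $|\omega_{n,\gamma}-\omega_\gamma|\leq cd^{-n}$. We define
\[D:=-\sum_{\gamma\in\Gamma}\omega_\gamma[\gamma]\qquad\text{and}\qquad V_v:=G_v+\sum_{\gamma\in\Gamma}\omega_\gamma\lambda_{\gamma,v}.\]
Since $R_n$ is regular and nowhere zero on $U$, its height over $\Qb(B)$ is $-\sum_\gamma\ord_\gamma R_n$. Hence $\deg D=\hh_f(Y)$. Finally,
\begin{equation}\label{error}
\hh_{f_t}(Y_t)-h_D(t)=\Sigma_t(V)+O(1),\qquad\text{and}\qquad|V_v|\leq2c_v\ \text{ outside }\bigcup_\gamma W_{\gamma,v}.
\end{equation}

\section{Finite energy at the degenerate parameters}

We fix $\gamma\in\Gamma$, we drop it from the notation, and we identify $t\in W_v$ with its coordinate $z$. The letter $C$ stands for constants that do not depend on $v$, $t$ or $n$. On the punctured disk, we put
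\[g_{n,v}:=u_{n,v}+\omega_n\lambda_v\qquad\text{and}\qquad g_v:=V_v=G_v+\omega\lambda_v,\]
so that
\begin{equation}\label{rate2}
|g_v-g_{n,v}|\leq2d^{-n}(c\lambda_v+c_v).
\end{equation}
The function $g_{n,v}$ is a positive multiple of $\M(z^{-\ord R_n}R_n)$. It therefore extends to a subharmonic function on $W_v$, finite at $0$. At a non-archimedean place, we extend these functions to the Berkovich disk, where the estimates above persist by continuity.

We write $u[t,r]$ for the mean of $u$ on the circle of center $t$ and radius $r$ if $v$ is archimedean. Otherwise, $u[t,r]$ is the value of $u$ at the Berkovich point of center $t$ and radius $r$. In both cases, $g_{n,v}[t,r]$ is a convex non-decreasing function of $\log r$. By \eqref{rate2}, it converges to $g_v[t,r]$, which has the same property.

\subsection{The energy estimate}
The following is the analogue for our problem of the main estimate of \cite{JR,GV1}, and it is proved in the same way.

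\begin{proposition}\label{energy}
For all $n$, we have $g_{n,v}\leq2c_v$ on $W_v$, and
\[\sum_vn_v\big(2c_v-g_{n,v}(0)\big)\leq C.\]
In particular, the non-negative numbers $b_v:=2c_v-\limsup_ng_{n,v}(0)$ satisfy $\sum_vn_vb_v<\infty$.
\end{proposition}

\begin{proof}
By \eqref{rate}, $g_{n,v}\leq2c_v+C\lambda_v$, and $\lambda_v$ tends to $0$ as $|t|\to1$. The first claim follows from the maximum principle.

Let $R_n^\gamma$ be the value of $z_\gamma^{-\ord R_n}R_n$ at $\gamma$. It is defined over $\K$, and it is a Chow form of the limit of $(f_t^n)_*Y_t$ as $t\to\gamma$. We have
\[g_{n,v}(0)=\frac{\M_v(R_n^\gamma)}{(q+1)\Delta d^{n(q+1)}}+\omega_n\log|\beta_v|_v.\]
By the product formula, the height of this limit cycle is non-negative. So \eqref{mahler} gives $\sum_vn_v\M_v(R_n^\gamma)\geq-Cd^{nq}$, whence $\sum_vn_vg_{n,v}(0)\geq-C$. The last claim is Fatou's lemma.
\end{proof}

When $Y$ is good at $\gamma$, the series $\sum_n(g_{n+1,v}(0)-g_{n,v}(0))$ is, up to normalization, the energy series of \cite{GV1} for the pair $(f_\gamma,Y_\gamma)$. Proposition~\ref{energy} does not need this assumption. Since $g_{n,v}(0)\leq g_{n,v}[0,r]$, it implies
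\begin{equation}\label{means}
g_v\leq2c_v\qquad\text{and}\qquad g_v[0,r]\geq2c_v-b_v\quad\text{for }0<r<1.
\end{equation}

\subsection{A lower bound at nearby parameters}
Fix a large constant $s_0\geq 1$. We say that $t\in W_v\setminus\{0\}$ is \emph{admissible} if $v\notin S$, or if $v\in S$ and $\lambda_v(t)>s_0$. At the other points, $g_v$ is bounded by \eqref{rate}. At an admissible point, the additive constants coming from the places of $S$ can be absorbed in $C\lambda_v(t)$.

\begin{proposition}\label{lower}
There are functions $\epsilon_v$ with $0\leq\epsilon_v\leq3b_v$ and $\epsilon_v(t)\to0$ as $t\to0$ such that, for every admissible $t$ and every $n\geq1$,
\[g_v(t)\geq-3b_v-Cn\,\epsilon_v(t)-Cnd^{-n}\lambda_v(t).\]
\end{proposition}

\begin{proof}
Put $s:=\lambda_v(t)$, so that $|t|=e^{-s}$. The function
\[\Theta(\tau):=g_v[t,e^{-\tau}],\qquad\tau\geq s/4,\]
is convex and non-increasing. We set $\epsilon_v(t):=\Theta(s/4)-\Theta(s/2)$, and we treat three ranges of radii in turn.

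\smallskip
\emph{Large disks.} We claim that $\Theta(s/2)\geq2c_v-3b_v$ and that $\epsilon_v$ has the stated properties. If $v$ is non-archimedean, then $\Theta(\tau)=g_v[0,e^{-\tau}]$ for $\tau\leq s$. The right-hand side is monotone in $\tau$ and lies between $2c_v-b_v$ and $2c_v$ by \eqref{means}. The claim follows.

If $v$ is archimedean, then $g_v$ is subharmonic and bounded above on the punctured disk. It extends to a subharmonic function on $W_v$, with $g_v(0)\geq2c_v-b_v$ by \eqref{means}. Apply the Poisson inequality at $0$ to the non-negative superharmonic function $2c_v-g_v$, on the disk of center $t$ and radius $e^{-s/2}$. This gives
\[2c_v-\Theta(s/2)\leq\frac{1+e^{-s/2}}{1-e^{-s/2}}\,\big(2c_v-g_v(0)\big)\leq3b_v.\]
It also shows that $\liminf_{t\to0}\Theta(s/2)\geq g_v(0)$. On the other hand, $\Theta(s/4)\leq2c_v$, and $\limsup_{t\to0}\Theta(s/4)\leq g_v(0)$ by upper semicontinuity. This proves the claim.

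\smallskip
\emph{Intermediate disks.} By convexity,
\begin{equation}\label{middle}
\Theta(s/2)-\Theta(\tau)\leq4\epsilon_v(t)\,\tau/s\qquad\text{for }\tau\geq s/2.
\end{equation}

\smallskip
\emph{Small disks.} On the disk $|t'-t|\leq e^{-2s}$, we have $\lambda_v\leq2s$. By \eqref{basic}, the norms of $F_{t'}$ and $R_{t'}$ are at most $e^{Cs}$ there. We also have $\|R_t\|\geq e^{-Cs}$ and $\|F_t(x)\|\geq e^{-Cs}\|x\|^d$. The Schwarz lemma gives
\[\|F_{t'}-F_t\|\leq e^{Cs}|t'-t|\qquad\text{and}\qquad\|R_{t'}-R_t\|\leq e^{Cs}|t'-t|.\]
It follows that
\[\dist(f_{t'}(x'),f_t(x))\leq e^{Cs}\max\{\dist(x',x),|t'-t|\}\]
for all $x,x'\in\PP^N$. By Lemma~\ref{hausdorff}, each $y'\in Y_{t'}$ is within distance $e^{Cs}|t'-t|^\kappa$ of some $y\in Y_t$. By induction on $n$, we get
\[\dist(f_{t'}^n(y'),f_t^n(y))\leq e^{C(n+1)s}|t'-t|^\kappa.\]

We now apply Lemma~\ref{flat} to $\bP_{t'}=F_{t'}^n$, with $\nu=d^n$. Its constant $\eta$ is at least $e^{-ns}$, provided $s_0$ is large. So there is $C_1\geq2$, independent of $v$, $t$ and $n$, such that the lemma applies on the disk $|t'-t|\leq e^{-C_1ns}$.

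On this disk, $u_{n,v}$ is constant if $v$ is non-archimedean, and it is within $Cnd^{-n}$ of a harmonic function otherwise. The function $\lambda_v$ is constant, resp.\ harmonic, on the same disk. By \eqref{rate}, we conclude that
\[\Theta(C_1ns)-g_v(t)\leq Cnd^{-n}s.\]
Adding this to \eqref{middle} with $\tau=C_1ns$, and using $\Theta(s/2)\geq-3b_v$, proves the proposition.
\end{proof}

\subsection{Summing over the places}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By \eqref{error} and \eqref{means}, we have $V_v\leq2c_v$ on $U(\C_v)$. This gives the upper bound.

For the lower bound, fix $\varepsilon>0$. By Proposition~\ref{energy}, there is a finite set $S'\supset S$ such that $\sum_\gamma\sum_{v\notin S'}3n_vb_{\gamma,v}\leq\varepsilon$. Next, choose $s'\geq s_0$ such that
\[\epsilon_{\gamma,v}(t')\leq\varepsilon\Big/\sum_{w\in S'}n_w\qquad\text{whenever }v\in S'\text{ and }\lambda_{\gamma,v}(t')>s'.\]
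When $v\in S'$ and $\lambda_v(t')\leq s'$, the value $V_v(t')$ is bounded in terms of $\varepsilon$, by \eqref{rate}. At all the other points of the disks we use Proposition~\ref{lower}, with the same $n$ everywhere. Since $\Sigma_t(\lambda)\leq Ch_B(t)$, we obtain
\[\Sigma_t(V)\geq-C_\varepsilon-C\varepsilon n-Cnd^{-n}h_B(t)\]
for every $n\geq1$. For $n=\lceil2\log_2h_B(t)\rceil$, the last term is bounded. As $C$ does not depend on $\varepsilon$, the lower bound follows from \eqref{error}.

Finally, $h_D-\hh_f(Y)h_B$ is a Weil height for an $\mathbb{R}$-divisor of degree zero. Such a divisor is a real combination of integral divisors of degree zero. Its height is therefore $O(h_B^{1/2})$ by N\'eron's theorem \cite[Theorem~B.5.9]{HS}, and it is bounded when $B=\PP^1$.
\end{proof}

\section{Bounded error for good subvarieties}

\subsection{Comparison with the degenerate fiber}
We keep the notation of the previous section. When $Y$ is good at $\gamma$, the factor $n$ in Proposition~\ref{lower} can be avoided. To do so, we compare $F_t^n$ with a regularization of $F_\gamma^n$, obtained as usual in pluripotential theory by taking a supremum over small balls.

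\begin{proposition}\label{goodprop}
Assume that $Y$ is good at $\gamma$. After enlarging $S$, we have $g_v\geq-Cb_v$ on $W_v\setminus\{0\}$ for $v\notin S$, and $g_v$ is bounded below on $W_v\setminus\{0\}$ for $v\in S$.
\end{proposition}

\begin{proof}
On $W_v$, divide $F$ and $R$ by powers of $z$ so that they are regular and non-zero at $0$. We still denote them by $F_t$ and $R_t$, and we write $Y_0$ for $Y_\gamma$. By \eqref{good}, $F_0^n$ is a system on $Y_0$. So $(F_t^n)_*R_t$ does not vanish at $t=0$, by (R1) and (R4). It differs from $R_n$ by a power of $z$, hence
\[g_{n,v}(t)=m_{R_t}(F_t^n)\qquad\text{for all }t\in W_v.\]

By \eqref{basic} and the maximum principle, the coefficients of $F_t$ and $R_t$ are bounded on $W_v$, and they are bounded by $1$ if $v\notin S$. Enlarging $S$, we may assume that $\|R_0\|=1$ for $v\notin S$. Then $\|R_t\|=1$ and $g_{0,v}\equiv0$ at these places.

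For $v\in S$, we multiply $F$ by a constant so that $\|F_t(x)\|\leq\|x\|^d$, and so that $\|F_t(x)\|\leq2^{-d}\|x\|^d$ if $v$ is archimedean. This changes the $g_{n,v}$ by uniformly bounded constants. At these places we thus have $g_{0,v}\leq C$ and, by Proposition~\ref{energy}, $g_{n,v}(0)\geq-C$.

Fix an admissible $t$ and an integer $n\geq1$. Put $s:=\lambda_v(t)$ and $\nu:=d^n$, and choose $\rho\in\C_v$ with $|\rho|=e^{-\kappa s/4}$. For $x\in\C_v^{N+1}$, consider
\[Q_x(A):=F_0^n(x+\rho Ax)\]
as a polynomial in the entries of a square matrix $A$. Let $\bP(x)$ be the tuple of its coefficients. Since $F_0^n\not\equiv0$, this is a system of degree $\nu$ on $\PP^N$.

If $v$ is non-archimedean, $\|\bP(x)\|$ is the supremum of $\|Q_x\|$ on the unit polydisk. Otherwise, this supremum lies between $\|\bP(x)\|$ and $\nu^C\|\bP(x)\|$. Looking at the constant term of $Q_x$, we see that $\psi_\bP\geq\psi_{F_0^n}$. By Lemma~\ref{compare},
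\begin{equation}\label{step1}
m_{R_0}(\bP)\geq g_{n,v}(0).
\end{equation}

\smallskip
\emph{Comparison with $F_t^n$.} Put $a:=\log2$ if $v$ is archimedean, and $a:=0$ otherwise. We claim that there is $\alpha\in(0,1)$, independent of $v$, $t$ and $n$, such that
\begin{equation}\label{pointwise}
\psi_\bP(x)\leq\alpha\,\psi_{F_t^n}(x)+a\qquad\text{when }\|x\|=1.
\end{equation}
Let $r:=e^{-\kappa s/8}$, and let $x'=x+\rho Ax$ with $A$ in the unit polydisk. For all $j\geq1$, we have
\[\|F_t^j(x)-F_0^j(x')\|\leq r.\]
In the non-archimedean case, this holds because the coefficients of $F_t^j$ are bounded by $1$ on $W_v$. In the archimedean case, $F^j$ is bounded by $1$ on $W_v\times\{\|x\|\leq2\}$. Cauchy's estimates then bound the difference by $C(|t|+|\rho|)$, which is at most $r$ if $s_0$ is large.

If $\|F_t^n(x)\|>r$, we deduce that $\|F_0^n(x')\|\leq e^a\|F_t^n(x)\|$. Then \eqref{pointwise} holds for every $\alpha\leq1$, since $\psi_{F_t^n}(x)\leq0$.

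Otherwise, let $j\in\{1,\dots,n\}$ be the first index with $\|F_t^j(x)\|\leq r$. Then $\|F_0^j(x')\|\leq e^ar$, so that
\[\psi_\bP(x)\leq d^{-j}\log r+a.\]
On the other hand, $\|F_t^{j-1}(x)\|>r$, and $\|F_t(y)\|\geq e^{-Cs}\|y\|^d$ for all $y$ by \eqref{basic}. Hence
\[\psi_{F_t^n}(x)\geq d^{1-j}(\log r-Cs)=d\,(1+8C/\kappa)\,d^{-j}\log r.\]
This proves \eqref{pointwise} with $\alpha^{-1}=d(1+8C/\kappa)$. By Lemma~\ref{compare}(2), we obtain
\begin{equation}\label{step2}
m_{R_t}(\bP)\leq\alpha^{q+1}g_{n,v}(t)+(1-\alpha^{q+1})g_{0,v}(t)+a.
\end{equation}

\smallskip
\emph{Moving the cycle.} It remains to compare $m_{R_t}(\bP)$ with $m_{R_0}(\bP)$. Let $|t'|\leq e^{-s/2}$. By the Schwarz lemma and Lemma~\ref{hausdorff}, each $y\in Y_{t'}$ is within distance $C|\rho|^2$ of some $x\in Y_0$. For suitable unit lifts, we can write $y=x+\rho A_0x$ with $\|A_0\|\leq C|\rho|$. Here $C=1$ if $v\notin S$. We then have
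\begin{equation}\label{subst}
Q_y(A)=Q_x(A+A_0+\rho AA_0).
\end{equation}

Assume first that $v$ is non-archimedean. Then $\|A_0\|<1$, and \eqref{subst} gives $\|\bP(y)-\bP(x)\|<\|\bP(x)\|$. Lemma~\ref{flat} applies on the disk $|t'|\leq e^{-s/2}$, which contains $t$. So $m_{R_t}(\bP)=m_{R_0}(\bP)$. Combining this with \eqref{step1} and \eqref{step2}, and letting $n\to\infty$, we get
\[\alpha^{q+1}g_v(t)\geq\limsup_{n\to\infty}g_{n,v}(0)-(1-\alpha^{q+1})g_{0,v}(t).\]
The right-hand side equals $-b_v$ if $v\notin S$, and it is bounded below if $v\in S$.

Assume now that $v$ is archimedean, and choose $n$ such that $s\leq\nu<ds$. The polynomial $Q_x$ has degree at most $\nu$. So its supremum on the polydisk of radius $1+2/\nu$ is at most $e^2$ times its supremum on the unit polydisk. By \eqref{subst} and Cauchy's estimates,
\[\|\bP(y)-\bP(x)\|\leq\nu^C|\rho|\,\|\bP(x)\|.\]
As $|\rho|$ is exponentially small in $s$ and $\nu<ds$, Lemma~\ref{flat} applies if $s_0$ is large. It gives a harmonic function $H$ on $|t'|\leq e^{-s/2}$ such that $|m_{R_{t'}}(\bP)-H(t')|\leq C$.

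Since $\psi_\bP\leq\psi_\bx$, we have $H\leq C$. By \eqref{step1}, $H(0)\geq-C$. Harnack's inequality then gives $H(t)\geq-C$, and \eqref{step2} gives $g_{n,v}(t)\geq-C$. Finally, $|g_v(t)-g_{n,v}(t)|\leq Cs/\nu\leq C$ by \eqref{rate2}. As $g_v$ is bounded at the non-admissible points, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB} and examples}\label{examples}
Replacing $Y$ by $f^m_*Y$ multiplies $\hh_{f_t}(Y_t)$ and $D$ by $d^m$, for the Chow form $R_m$. So we may assume that $Y$ is good at every $\gamma\in\Gamma$. By \eqref{error} and Proposition~\ref{goodprop}, the function $V_v$ is bounded below for $v\in S$, and $V_v\geq-C\sum_\gamma b_{\gamma,v}$ for $v\notin S$. By Proposition~\ref{energy}, $\Sigma_t(V)$ is then bounded below independently of $t$. The upper bound is given by Theorem~\ref{thmA}, so Theorem~\ref{thmB} is proved.

\begin{example}
Let $N\geq2$, and let $F_t=F'+tF''$, $t\in\PP^1$, be a general pencil of homogeneous maps of degree $d\geq2$ of $\mathbb{A}^{N+1}$, defined over a number field. The pencil meets the resultant hypersurface only at general points. So, at each degenerate parameter $\gamma$, the scheme $I_\gamma$ is a single reduced point. We enlarge $\K$ so that these parameters and these points are rational.

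On the blow-up of $I_\gamma$, the map $f_\gamma$ becomes a morphism given by the ample class $dH-E$, where $H$ is the hyperplane class and $E$ is the exceptional divisor. This morphism is finite, of degree $d^N-1$. Consequently, the degree over $\K$ of a point $x\in\bigcup_nf_\gamma^{-n}(I_\gamma)$ is a product of integers smaller than $d^N$.

Let $\theta$ be an algebraic number whose degree over $\K$ is a prime $p>d^N$. It still has degree $p>N$ over each of the fields $\K(x)$. So the hyperplane
\[x_0+\theta x_1+\dots+\theta^Nx_N=0\]
contains none of these points $x$. Every subvariety $Y$ of this hyperplane defined over $\Qb(t)$, of any dimension, is therefore good at all parameters. By Theorem~\ref{thmB},
\[\hh_{f_t}(Y_t)=\hh_f(Y)\,h(t)+O(1),\]
where $h$ is the naive height on $\PP^1$.
\end{example}

\end{document}
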